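\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{{\mathbf A}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fn}{{\mathfrak n}}
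\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\vt}{{\vartheta}}
\newcommand{\ov}[1]{{\overline{#1}}}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[Simple zeros of Katz $p$-adic $L$-functions]{Simple zeros of Katz
$p$-adic $L$-functions\\ outside the range of interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a self-dual Hecke character of an imaginary quadratic field
with non-zero central $L$-value. The Katz $p$-adic $L$-function vanishes at
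the conjugate of $\phi$, which lies outside its range of interpolation, and
Rubin's variant of the $p$-adic Birch and Swinnerton-Dyer conjecture suggests
that this zero is simple.

We prove that it is simple for all but finitely many $\phi$ unramified
outside a given finite set, the weight and the conductor being allowed to
vary together. For every $\phi$ we express the derivative as a $p$-adic
height on a restricted Selmer group. Over an arbitrary CM field, we prove that
the zeros forced by root numbers are simple at all self-dual characters, of
every infinity type, that are sufficiently ramified at an auxiliary prime of
degree one.
\end{abstract}

\maketitle

\section{Introduction} \label{S:intro}

In this paper we show that the zeros which Katz's $p$-adic $L$-function is
forced to have at self-dual Hecke characters are almost always simple,
uniformly in the weight.

Let $K$ be an imaginary quadratic field of any class number, and let $p$ be an
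odd prime that splits in $K$ as $\fp\fp^*$. We regard Hecke characters
$\lambda$ of $K$ as $p$-adic Galois characters, and we write $\lambda^*$ for
the conjugate of $\lambda$ under $\Gal(K/\bQ)$. Say that $\lambda$ is
\emph{self-dual} if its restriction to the ideles of $\bQ$ is the product of
the cyclotomic character and the quadratic character of $K$. An algebraic
self-dual character has infinity type $(k+1,-k)$ for some $k\in\bZ$, and it
is in the range of interpolation of the Katz $p$-adic $L$-function $\cL_\fp$
if and only if $k\geq0$. Thus exactly one of $\lambda$ and $\lambda^*$ is in
this range. For $s$ near $1$, put
\begin{equation} \label{E:line}
L_\fp(\lambda,s):=\cL_\fp\bigl(\lambda\cdot\exp((s-1)\log_p\lambda)\bigr).
\end{equation}

The basic example is the character $\psi$, of type $(1,0)$, of an elliptic
curve $E/\bQ$ with complex multiplication by $O_K$. If $E(\bQ)$ has rank $r$,
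then $L_\fp(\psi,s)$ and $L_\fp(\psi^*,s)$ are expected to vanish at $s=1$ to
orders $r$ and $|r-1|$ respectively. The second prediction is due to Rubin
\cite{R,R1}, who proved it in analytic rank one; his formula for
$\cL_\fp(\psi^*)$ has since been extended to other characters in
\cite{BDP,LVW}. For $r=0$, Agboola \cite{A1} introduced restricted Selmer
groups and a height pairing on them, and showed that the zero of
$L_\fp(\psi^*,s)$ is simple if this pairing is non-degenerate. In
\cite[Theorem A]{A2} he gave a formula for the derivative, and he announced
analogues for the characters $\psi^{k+1}\psi^{*-k}$.

The same theorem also asserts that the zero at $\psi^*$ is always simple when
$\cL_\fp(\psi)\neq0$. However, one step in the proof of this assertion is
equivalent to the assertion itself (see Remark \ref{R:gap}). We therefore
treat the question as open, and we do not use any result of \cite{A2}.

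To state our first theorem, let $\lambda$ be algebraic and self-dual, with
values in a finite extension $L$ of $\bQ_p$. Set $V:=L(\lambda)$ and
$V^*:=L(\lambda^*)$. The \emph{restricted Selmer groups} are
\begin{align*}
\Sel_\fp(V)&:=\Ker\bigl(H^1(K,V)\to H^1(K_\fp,V)\bigr),\\
\Sel_{\fp^*}(V^*)&:=\Ker\bigl(H^1(K,V^*)\to H^1(K_{\fp^*},V^*)\bigr).
\end{align*}
Complex conjugation gives an isomorphism $y\mapsto y^c$ from the first to the
second. In Section \ref{S:height} we recall the height pairing $[\,,\,]$
between them, and the functional $\Col$ on $H^1(K_\fp,V^*)$ given by Coleman
power series.

\begin{Thm} \label{T:A}
Let $S$ be any finite set of primes of $K$, possibly containing $\fp$ and
$\fp^*$.

(a) Let $\phi$ run over the self-dual characters unramified outside $S$, of
all infinity types $(k+1,-k)$ with $k\geq0$, and let $r(\phi)$ be the
dimension of the Bloch--Kato Selmer group of $\phi$. With finitely many
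exceptions in all, we have $r(\phi)\leq1$ and
$$
\ord_{s=1}L_\fp(\phi,s)=r(\phi),\qquad
\ord_{s=1}L_\fp(\phi^*,s)=|r(\phi)-1|.
$$

(b) Let $\lambda$ be any algebraic self-dual character with
$\cL_\fp(\lambda)\neq0$. Then $\cL_\fp(\lambda^*)=0$, both restricted Selmer
groups are one-dimensional, and $\Col$ is injective on $\Sel_{\fp^*}(V^*)$.
For $y\in\Sel_\fp(V)$ and $y^*\in\Sel_{\fp^*}(V^*)$, we have
$$
\Col(y^c)\cdot\Col(y^*)\cdot L'_\fp(\lambda^*,1)
=\epsilon_\lambda\cdot[y,y^*]\cdot\cL_\fp(\lambda),
$$
where $\epsilon_\lambda=\pm1$ is the local sign in \eqref{E:rec}.

(c) The pairing $[\,,\,]$ is non-degenerate, and $L_\fp(\lambda^*,s)$ has a
simple zero at $s=1$, for all but finitely many of the characters $\lambda$ in
(b) that are unramified outside $S$.
\end{Thm}

Suppose in (b) that $\lambda$ has type $(k+1,-k)$ with $k\geq0$, and conductor
prime to $p$. Then the formula reads
\begin{multline} \label{E:explicit}
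k!^2\Bigl(1-\frac1\alpha\Bigr)^2\exp^*_\fp(y^c)\cdot\exp^*_\fp(y^*)\cdot
L'_\fp(\lambda^*,1)\\
=\epsilon_\lambda\Bigl(1-\frac\alpha p\Bigr)^2[y,y^*]\cdot\cL_\fp(\lambda),
\end{multline}
where $\alpha^{-1}$ is the crystalline Frobenius eigenvalue of $V^*$ at $\fp$
and the $p$-adic periods are absorbed in $\exp^*_\fp$. For $\lambda=\psi$ we
have $\alpha=\psi^*(\fp)$, and this is the formula of \cite[Theorem A(b)]{A2}
in a different normalisation. If instead $k<0$, then the restricted Selmer
groups are Bloch--Kato Selmer groups, and (c) is the non-degeneracy of the
usual $p$-adic height.

Part (b) is proved by a short argument with elliptic units, along the lines of
\cite{R} and \cite{A2}. The main point is the simplicity of the zero. Our
proof of this makes no use of elliptic units, and its principal step is valid
over any CM field.

So let $K$ now be a CM field with maximal real subfield $F$. Assume that $p$
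is odd and unramified in $F$, and let $\Sigma$ be a $p$-ordinary CM type of
$K$. Define self-duality using the ideles of $F$, and define
$L_\Sigma(\lambda,s)$ as in \eqref{E:line} from the Katz $p$-adic $L$-function
$\cL_\Sigma$. An algebraic self-dual $\lambda$ has type
$(k_\sigma+1,-k_\sigma)_{\sigma\in\Sigma}$ and a root number
$w(\lambda)=\pm1$. Define $e(\lambda)\in\{0,1\}$ by
$$
(-1)^{e(\lambda)}=w(\lambda)\cdot(-1)^{\#\{\sigma\,:\,k_\sigma<0\}}.
$$
If $e(\lambda)=1$, then $\cL_\Sigma(\lambda)=0$. The definition of $e$ extends
to non-algebraic self-dual characters (see Section \ref{S:branch}).

\begin{Thm} \label{T:B}
Let $S$ be a finite set of primes $v$ of $F$ with $F_v=\bQ_{\ell_v}$, where
the $\ell_v$ are distinct from each other and from $p$. Let $\fn$ be a
non-zero ideal of $O_K$. There is an integer $n_0$ with the following
property. If $\lambda$ is a self-dual character whose conductor away from $S$
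and $p$ divides $\fn$, and whose conductor is divisible by $v^{n_0}$ for some
$v\in S$, then
$$
\ord_{s=1}L_\Sigma(\lambda,s)=e(\lambda).
$$
\end{Thm}

Here nothing is assumed about the infinity type of $\lambda$ or about its
ramification above $p$. The conditions on $S$ cannot be dropped (see Remark
\ref{R:sharp}).

The case $e=0$ concerns values of $\cL_\Sigma$, and is close to the theorems
on non-vanishing modulo $p$ in \cite{H1,Fi,BHTY}. Our concern is the case
$e=1$. Self-dual characters fall into infinitely many $p$-adic families of
dimension $[F:\bQ]$, which we call branches. Results of Rubin
\cite[Appendix]{AH} and Burungale \cite{Bu}, applied to heights by Burungale
and Disegni \cite{BD}, show under various hypotheses that the derivative of
$\cL_\Sigma$ does not vanish identically on a branch. This leaves room for a
divisor of zeros on every branch. Theorem \ref{T:B} says that, on all but
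finitely many of the branches in question, the derivative has no zero at all.

We expect that there are no exceptions in Theorem \ref{T:A}(c), but we have
not been able to prove this. Our method does not locate the exceptional
characters. In particular it does not decide, for a given elliptic curve $E$,
whether the zero at $\psi^*$ itself is simple.

The proof of Theorem \ref{T:B} adapts to derivatives the method of Hida
\cite{H1}, which goes back to Sinnott \cite{Si}. We write $\cL_\Sigma$ as a
sum of CM values of an Eisenstein measure, using toric sections as in Hsieh
\cite{Hs}. Following Burungale \cite{Bu}, we find a Fourier coefficient that
vanishes to order at most one in the cyclotomic variable. The leading Taylor
coefficient of the measure, divided by its content, then has a reduction
$\ov f$ modulo $p$ which \emph{does not vary along a branch}. A single zero of
the derivative anywhere on a branch therefore produces a linear relation
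between values of $\ov f$ at CM points. Infinitely many such relations
contradict a Zariski density theorem. The original proof of the density
theorem of \cite{H1} has a gap (see \cite[\S1.1]{BHTY}), so we prove the
version that we need. For this we borrow from Edixhoven \cite{E} the idea of
playing large monodromy against stability under Hecke correspondences.

The paper is arranged as follows. Section \ref{S:branch} concerns branches and
root numbers, and Section \ref{S:height} contains the proof of Theorem
\ref{T:A}(b). We prove the density theorem in Section \ref{S:igusa} and apply
it to CM points in Section \ref{S:cm}. The Eisenstein measure is described in
Section \ref{S:eis}. In Section \ref{S:proof} we prove Theorem \ref{T:B} and
the rest of Theorem \ref{T:A}.
\medskip

\noindent{\bf Notation and conventions.} Except in Section \ref{S:height},
$K/F$, $p$ and $\Sigma$ are as in Theorem \ref{T:B}. We put $d:=[F:\bQ]$, we
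write $\eta$ for the quadratic character of $K/F$, and we fix an isomorphism
$\bC\simeq\bC_p$. The set of places above $p$ induced by $\Sigma$ is
$\Sigma_p$; when $F=\bQ$, it is $\{\fp\}$.

We follow the conventions of \cite{Hs}. Reciprocity maps are geometrically
normalised, and a character of type $(a_\sigma,b_\sigma)_\sigma$ is the
$p$-adic avatar of an idele class character with archimedean part
$\prod_\sigma z_\sigma^{a_\sigma}\ov z_\sigma^{\,b_\sigma}$. ``Type $(k,0)$''
means type $(k,0)$ at every $\sigma\in\Sigma$. The central $L$-value of a
self-dual $\lambda$ is $L(\lambda,0)$. We write $\bN$ for the cyclotomic
character of $K$, so that $\lambda\lambda^*=\bN$ for self-dual $\lambda$, and
$\langle\,\cdot\,\rangle$ for the projection $\bZ_p^\times\to1+p\bZ_p$. The
standard additive character of $\bA_F/F$ is $\be$.

We set $\bF:=\ov\bF_p$. The symbol $\cO$ denotes the ring of integers of a
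sufficiently large finite extension of $W(\bF)[1/p]$. A bar over an
$\cO$-valued object denotes its reduction to $\bF$.

Let $\bA$ be the ring of finite adeles of $F$ away from $p$, and put
$G:=\GL_2(\bA)$ and $G^1:=\SL_2(\bA)$. Fix a purely imaginary $\vt\in K$ which
is a unit above $p$ and has positive imaginary part at each $\sigma\in\Sigma$.
We identify $K$ with the space $F^2$ of row vectors by $a\vt+b\mapsto(a,b)$.
Multiplication then gives the embedding
\begin{equation} \label{E:embed}
K^\times\to\GL_2(F);\qquad
a\vt+b\mapsto\begin{pmatrix}b&a\vt^2\\a&b\end{pmatrix}.
\end{equation}
We set $T:=(K\otimes_F\bA)^\times\subset G$ and $T^1:=T\cap G^1$. Finally,
$u(y):=\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$.

\section{Branches and root numbers} \label{S:branch}

In this section we restate our problem in terms of elements of an Iwasawa
algebra.

Let $\Gamma^+\simeq\bZ_p$ and $\Gamma^-\simeq\bZ_p^d$ be the Galois groups of
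the cyclotomic and anticyclotomic extensions of $K$, and put
$\Gamma:=\Gamma^+\times\Gamma^-$. A character $\nu$ of $\Gamma^-$ is trivial
on $\bA_F^\times$ and unramified outside $p$. It is also trivial on
$K_v^\times$ for each finite place $v$ of $F$ that does not split in $K$,
because $\Gamma^-$ is torsion-free. The \emph{branch} through a self-dual
character $\lambda$ is the set of all $\lambda\nu$. There are only finitely
many branches with a given prime-to-$p$ conductor.

On each branch we use the Katz measure of that conductor (see \cite{K},
\cite{HT}, and the introduction of \cite{Hs}). The function
$\kappa\mapsto\cL_\Sigma(\lambda\kappa)$ on characters of $\Gamma$ is given by
an element of $\cO[[\Gamma]]$. For each fixed $k\geq1$, and all
$\xi=\lambda\kappa$ of type $(k,0)$, it satisfies
\begin{equation} \label{E:interp}
\cL_\Sigma(\xi)\doteq\prod_{w\in\Sigma_p}
\frac{L(\xi_w,0)}{\epsilon(\xi_w,0)L(\xi_w^{-1},1)}\cdot L^{(p)}(\xi,0).
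\end{equation}
Here $L^{(p)}$ omits the Euler factors above $p$, and $\doteq$ denotes
equality up to a factor $C\kappa(\gamma)$, with $C\neq0$ and $\gamma\in\Gamma$
independent of $\kappa$. Such factors do not affect orders of vanishing.
Define $\cL^{(i)}$ by
$$
\cL_\Sigma(\lambda\nu\langle\bN\rangle^s)
=\sum_{i\geq0}\cL^{(i)}(\lambda\nu)\,s^i.
$$
As a function of $\nu$, each $\cL^{(i)}$ lies in $\cO[[\Gamma^-]]$.

\begin{lemma} \label{L:sign}
(a) Every branch contains a character of type $(1,0)$.

(b) The function $e$ is constant on the algebraic characters of a branch. We
extend it by this constant to the whole branch.

(c) The function $\cL^{(0)}$ vanishes identically on a branch if and only if
$e=1$ there.

(d) We have $\ord_{s=1}L_\Sigma(\lambda,s)=e(\lambda)$ if and only if
$\cL^{(e(\lambda))}(\lambda)\neq0$.
\end{lemma}

\begin{proof}
(a) Self-dual characters of type $(1,0)$ exist, since the prescribed
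restrictions to $\bA_F^\times$ and $K_\infty^\times$ agree on
$F_\infty^\times$. The quotient of any two self-dual characters is trivial on
$\bA_F^\times$, and so is the product of a character of finite order and a
character of $\Gamma^-$.

(b) Write $w(\lambda)$ as a product of local root numbers over the places $v$
of $F$, using the additive character $x\mapsto\be(\mathrm{Tr}_{K/F}(\vt x))$.
The factor at a split place is $1$. The factor at a finite non-split place is
constant on the branch, since $\nu_v=1$. The factor at $\sigma$ is a fixed sign
times the sign of $2k_\sigma+1$.

(c) If $e=1$, the characters of type $(1,0)$ on the branch have root number
$-1$. They are Zariski dense, so $\cL^{(0)}=0$ by \eqref{E:interp}. If $e=0$,
then \cite[Theorem A]{Hs} shows that $\cL^{(0)}$ has finite $\mu$-invariant.

(d) The homomorphism $\log_p\lambda-\frac12\log_p\bN$ factors through
$\Gamma^-$. If $e(\lambda)=1$, it follows from (c) that
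$L_\Sigma(\lambda,1)=0$ and $L'_\Sigma(\lambda,1)=\frac12\cL^{(1)}(\lambda)$.
The case $e(\lambda)=0$ is clear.
\end{proof}

When $F=\bQ$, the equality $w(\lambda)=w(\lambda^*)$ gives
\begin{equation} \label{E:flip}
e(\lambda)+e(\lambda^*)=1.
\end{equation}

\section{Restricted Selmer groups and $p$-adic heights} \label{S:height}

Here we prove Theorem \ref{T:A}(b). Throughout this section $K$ is imaginary
quadratic, and $\lambda$ is algebraic and self-dual, with
$\cL_\fp(\lambda)\neq0$ and prime-to-$p$ conductor $\ff$. Global cohomology is
that of the maximal extension of $K$ unramified outside $p\ff$. We fix a basis
of $\bZ_p(1)$, and use it to identify $V^*$ with $L(\lambda^{-1})(1)$ and $V$
with $L(\lambda^{*-1})(1)$.

The representations $V$ and $V^*$ are Tate duals of one another, and have
weight $-1$. Hence their local $H^0$ and $H^2$ vanish at every finite place.
Their local $H^1$ has dimension one at $\fp$ and $\fp^*$, and is zero
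elsewhere.

We need three known facts.

(i) The elliptic units of $K(\ff p^\infty)$ give classes
$z(\xi)\in H^1(K,L(\xi^{-1})(1))$, which vary analytically with $\xi$ near
$\lambda$ and $\lambda^*$ and satisfy $z(\xi)^c=z(\xi^*)$. They belong to
Euler systems. So if $z(\xi)\neq0$, with $\xi\in\{\lambda,\lambda^*\}$, then no
non-zero class in $H^1(K,L(\xi))$ is everywhere locally trivial
\cite[Theorem 2.2.3, \S3.3 and Chapter 6]{R2}.

(ii) The Coleman map at $\fp$, which sends a norm-coherent unit with Coleman
series $g$ to the measure attached to $(1-\varphi/p)\log g$, specialises to an
analytic family of functionals
$$
\Col:H^1(K_\fp,L(\xi^{-1})(1))\to\cO[1/p].
$$
They are injective for $\xi=\lambda,\lambda^*$, and
$\Col(z(\xi))=\cL_\fp(\xi)$ (see \cite[II.4.14 and III.1.3]{dS}). We use this
last equality to fix the normalisation of $\cL_\fp$.

(iii) By the explicit reciprocity law (see \cite[Theorems 4.15 and 4.17]{LZ}),
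local Tate duality is given by
\begin{equation} \label{E:rec}
\langle a,b\rangle_\fp=\epsilon_\lambda\Col(a)\Col(b),\qquad
a\in H^1(K_\fp,V),\ b\in H^1(K_\fp,V^*),
\end{equation}
for a sign $\epsilon_\lambda$ that depends only on $\lambda_\fp$. In the
situation of \eqref{E:explicit} we also have
$$
\Col(b)=\pm\,k!\,\frac{1-\alpha^{-1}}{1-\alpha/p}\,\exp_\fp^*(b).
$$
Here $\exp_\fp^*(b)\in t^k\cO[1/p]\otimes_LV^*$ is viewed as a scalar by
dividing by the $k$-th power of Fontaine's element $t$. Thus
\eqref{E:explicit} follows from Theorem \ref{T:A}(b).

\begin{proposition} \label{P:rank}
We have $\cL_\fp(\lambda^*)=0$ and $H^2(K,V)=0$. Moreover,
\begin{align*}
\Sel_\fp(V)&=H^1(K,V)=L\cdot z(\lambda^*),\\
\Sel_{\fp^*}(V^*)&=H^1(K,V^*)=L\cdot z(\lambda),
\end{align*}
and $\loc_\fp z(\lambda)$ and $\loc_{\fp^*}z(\lambda^*)$ are non-zero.
\end{proposition}

\begin{proof}
Lemma \ref{L:sign}(c) and \eqref{E:flip} give $e(\lambda)=0$ and
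$e(\lambda^*)=1$, so $\cL_\fp(\lambda^*)=0$. By (ii),
$\loc_\fp z(\lambda)\neq0$ and $\loc_\fp z(\lambda^*)=0$. Conjugation gives
the corresponding statements at $\fp^*$. In particular $z(\lambda^*)\neq0$, so
(i) and Poitou--Tate duality show that $H^2(K,V)=0$. The Euler characteristic
formula now gives $\dim H^1(K,V)=1$. The assertion about $V^*$ follows by
conjugation.
\end{proof}

Let $\tilde V:=V\otimes L[X]/(X^2)$, with the Galois action twisted by
$1-X\log_p\lambda^*$. As $H^2(K,V)=0$, each $y\in\Sel_\fp(V)$ lifts to some
$\tilde y\in H^1(K,\tilde V)$. Then $\loc_\fp\tilde y=Xy'$ for a unique
$y'\in H^1(K_\fp,V)$, which is independent of the lift by Proposition
\ref{P:rank}. We set
$$
[y,y^*]:=\langle y',\loc_\fp y^*\rangle_\fp.
$$
Up to the choice of sign, this is Nekov\'a\v r's height pairing
\cite[\S11.1]{N} for the restricted local conditions and the homomorphism
$\log_p\lambda^*$: the map $y\mapsto y'$ is the Bockstein map of the Selmer
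complex.

\begin{proof}[Proof of Theorem \ref{T:A}(b)]
Only the formula remains. Both of its sides are linear in $y$, so we may take
$y=z(\lambda^*)$, and then $\Col(y^c)=\cL_\fp(\lambda)$. As a lift of $y$ we
take $\tilde y=z(\lambda^*(1+X\log_p\lambda^*))$. By (ii),
$$
X\Col(y')=\Col(\tilde y)=X\cdot L'_\fp(\lambda^*,1).
$$
Hence \eqref{E:rec} gives
$[y,y^*]=\epsilon_\lambda L'_\fp(\lambda^*,1)\Col(y^*)$. Now multiply by
$\epsilon_\lambda\Col(y^c)$.
\end{proof}

\begin{corollary} \label{C:rank}
Let $\phi$ be self-dual of type $(k+1,-k)$ with $k\geq0$. If
$\cL_\fp(\phi)\neq0$, then $r(\phi)=0$. If $\cL_\fp(\phi^*)\neq0$, then
$r(\phi)=1$.
\end{corollary}

\begin{proof}
The Hodge--Tate weights show that the Bloch--Kato Selmer group is the kernel
of $\loc_{\fp^*}$ on $H^1(K,L(\phi))$. Apply Proposition \ref{P:rank} with
$\lambda=\phi$ or $\lambda=\phi^*$.
\end{proof}

\begin{remark} \label{R:gap}
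The non-vanishing of $z(\lambda^*)$ says nothing about the class $y'$, and
this is the difficulty with the proof of \cite[Theorem 8.4(a)]{A2}. In the
notation of that paper, put
$M=(U^*_{\infty,\fp}\otimes\bQ)/\ov\cE^*_\infty$. The canonical Selmer class
is the image of an element $\sigma\in M[\vt^*]$ under an injective map
\cite[Propositions 2.6 and 7.2]{A2}. The proof observes that a multiple zero
would put $\sigma$ in $\vt^*M$, and infers that the class vanishes. But after
localising at $(\vt^*)$, the module $M$ is cyclic of length
$\ord_{s=1}L_\fp(\psi^*,s)$, and $\sigma$ generates its socle. If the length
exceeds one, then $\sigma$ is a non-zero element of $\vt^*M$. So the inference
is valid exactly when the zero is simple. \qed
\end{remark}

\section{Zariski density in Igusa varieties} \label{S:igusa}

We return to an arbitrary CM field. The aim of this section is a criterion for
a set of points to be dense in a power of an Igusa variety.

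We first recall some standard facts (see \cite[\S4.2]{H2}, \cite[\S2]{Hs} and
\cite[Chapter I]{K}). Fix $m\geq1$ and a compatible system of prime-to-$p$
roots of unity. Let $I/\bF$ classify, up to prime-to-$p$ isogeny, ordinary
abelian schemes $A$ of dimension $d$ with the following structures: an action
of $O_F$, a prime-to-$p$ polarisation, a symplectic $\bA$-linear level
structure $\bA^2\simeq V^{(p)}A$, and an $O_F$-linear embedding
$\mu_{p^m}\otimes O_F\to A$. The group $G^1$ acts on $I$ on the right, through
the level structure. Let $U\subset G^1$ be a principal congruence subgroup of
level $N\geq3$. Then $I\to I_U:=I/U$ is a $U$-torsor. The variety $I_U$ is
irreducible of dimension $d$, and is finite \'etale over the ordinary locus of
a connected Hilbert modular variety. It carries a universal abelian scheme.

A $p$-adic modular form $f$ of level $U$ is a function on the formal lifting
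of the tower of the $I_U$, as $m\to\infty$. By the $q$-expansion principle,
its supremum norm $\|f\|$ is the supremum of the absolute values of its
Fourier coefficients. The group $G^1$ acts on such forms by isometries. If $f$
is defined over $\cO$, then $\ov f$ is a regular function on $I_U$ for $m$
large.

We shall use four theorems.

(Z) Let $A$ and $B$ be abelian varieties over a finitely generated field of
odd characteristic $p$, and let $q\neq p$ be prime. Then $V_qA$ is a
semisimple Galois module, and
$\Hom(A,B)\otimes\bQ_q=\Hom_{\Gal}(V_qA,V_qB)$ (Zarhin \cite{Z}).

(G) An abelian variety of CM type over an algebraically closed field of
characteristic $p$ is isogenous to one defined over $\bF$ (Grothendieck; see
\cite{O}).

(T) A proper open subgroup of $\SL_2(\bQ_q)$ is compact (Tits; see \cite{P}).

(C) For a prime $q\nmid pN$, the $\SL_2(F\otimes\bQ_q)$-Hecke orbit of an
ordinary point is Zariski dense in a connected Hilbert modular variety of
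level $N$ over $\bF$ (Chai \cite[\S\S3--5]{C}). For $F=\bQ$ this says only
that the orbit is infinite.

\begin{theorem} \label{T:dense}
Let $J$ be a finite set, and let $q\nmid pN$ be a prime that splits completely
in $K$. Let $\Xi_1,\Xi_2,\dots$ be non-empty subsets of $I(\bF)^J$, each
stable under the diagonal action of the $q$-component of $T^1$. Assume the
following.

(a) For each $i\in J$ and $y\in I_U(\bF)$, only finitely many $\Xi_n$ contain
a point whose $i$-th coordinate lies above $y$.

(b) For each $M\geq1$ and $i\neq j$, only finitely many $\Xi_n$ contain a
point whose $i$-th and $j$-th coordinates are related by an $O_F$-linear
isogeny of degree at most $M$.

Then the image of $\bigcup_n\Xi_n$ is Zariski dense in $I_U^J$.
\end{theorem}

\begin{proof}
Let $Z$ be the closure of this image. As $I_U^J$ is noetherian, we may discard
finitely many $\Xi_n$ and assume that discarding finitely many more does not
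change $Z$. Let $Y$ be an irreducible component of $Z$ of maximal dimension.
Every non-empty open subset of $Y$ then meets the images of infinitely many
$\Xi_n$.

Let $\cK$ be the function field of $Y$, and let $A_i/\cK$ be the abelian
variety given by the $i$-th projection. By (a), no projection $Y\to I_U$ is
constant. By (b), there is no $O_F$-linear isogeny $A_i\to A_j$ over $\ov\cK$
for $i\neq j$, since one would specialise to isogenies of fixed degree on a
dense open subset of $Y$. Fix a prime $\fq\mid q$ of $F$, so that
$F_\fq=\bQ_q$, and put $V_i:=V_\fq A_i$.
\smallskip

\emph{Step 1: the image of the absolute Galois group of $\cK$ is open in
$\prod_i\SL(V_i)$.}

We claim that the algebra $\End^0_F(A_i)$ of $F$-linear endomorphisms over
$\ov\cK$ is $F$. By specialisation to a closed point, which is ordinary, it
embeds in a quadratic CM extension of $F$. If it were larger than $F$, then by
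(G) the variety $A_i$ would be a quotient of $B_{\ov\cK}$ by a finite subgroup
scheme, for some ordinary $B/\bF$. Such a subgroup scheme is a product of an
\'etale group and a multiplicative group, and so is defined over $\bF$. Then
$A_i$ and all of its structures would be defined over $\bF$, and the $i$-th
projection would be constant. This proves the claim.

Choose a finitely generated field of definition $\cK_0$ with $\cK_0\bF=\cK$.
Let $\fg$ be the Lie algebra of the image of its Galois group in
$\prod_i\GL(V_i)$. By (Z), the $\fg$-modules $V_i$ are absolutely irreducible.
A non-zero $F$-linear homomorphism $A_i\to A_j$ would therefore be an isogeny,
so (Z) also shows that the $V_i$ are pairwise non-isomorphic.

It follows that $\fg$ is reductive and that $\fg':=[\fg,\fg]$ maps onto each
$\mathfrak{sl}(V_i)$. The centre of $\fg$ acts on all of the $V_i$ by the same
scalar, because each $\det V_i$ is the cyclotomic character. So the $V_i$ are
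pairwise non-isomorphic as $\fg'$-modules. Every automorphism of
$\mathfrak{sl}_2(\bQ_q)$ is induced by $\GL_2(\bQ_q)$. Hence the maps
$\fg'\to\mathfrak{sl}(V_i)$ have distinct kernels, and
$\fg'=\prod_i\mathfrak{sl}(V_i)$. Since $\cK/\cK_0$ is abelian, Step 1
follows.
\smallskip

\emph{Step 2: the inverse image of $Y$ in $I^J$ is stable under
$\SL_2(F_\fq)^J$.}

Write $U=U_\fq U^\fq$. The group $\SL_2(F_\fq)^J$ acts on $(I/U^\fq)^J$, and
the projection $\rho$ from this scheme to $I_U^J$ is a $U_\fq^J$-torsor. Let
$\tilde Z$ be the closure of the image of $\bigcup_n\Xi_n$ in $(I/U^\fq)^J$.
As $\rho$ is integral, $\rho(\tilde Z)=Z$. Choose $\zeta\in\tilde Z$ above the
generic point of $Y$, and let $H$ be its stabiliser in $\SL_2(F_\fq)^J$. The
group $H\cap U_\fq^J$ is the monodromy group of Step 1, so $H$ is open.

The $\fq$-component of $T^1$ is isomorphic to $\bQ_q^\times$. Choose an
element $h$ of it whose powers are unbounded. The points $\zeta h^j$ lie in
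$\tilde Z$, and their residue fields have transcendence degree $\dim Z$. They
therefore lie above generic points of $Z$, and so fall into finitely many
$U_\fq^J$-orbits. Thus there is a $j_0$ such that $h^{j_0}u_jh^{-j}\in H$ for
infinitely many $j$, with $u_j\in U_\fq^J$. In particular, every projection of
$H$ to $\SL_2(F_\fq)$ is unbounded, and hence surjective by (T). The
intersection of $H$ with each factor is then open and normal in that factor,
and so is the whole factor. We conclude that $H=\SL_2(F_\fq)^J$.

It follows that $\zeta$ is the only point above the generic point of $Y$. As
$\rho$ is flat, $\rho^{-1}(Y)$ is the closure of $\zeta$, and it is stable
under $H$.
\smallskip

\emph{Step 3.} Applying Step 2 to each $\fq\mid q$, we see that $Y$ contains a
product of $\SL_2(F\otimes\bQ_q)$-Hecke orbits. By (C), the closure of each of
these orbits has dimension $d$, and so is equal to $I_U$. Hence $Y=I_U^J$.
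\end{proof}

\section{CM points} \label{S:cm}

We now describe the points to which Theorem \ref{T:dense} will be applied, and
the action of Frobenius on them.

Let $S$ be a non-empty set of primes as in Theorem \ref{T:B}, and put
$F_S:=\prod_{v\in S}F_v$. For each finite place $v$ of $F$, let $C_v$ be the
maximal compact subgroup of $K_v^\times/F_v^\times$. Set
$$
\cG:=\bA_K^\times\Big/K^\times\bA_F^\times K_\infty^\times
\prod_{v\notin S}C_v.
$$
The map $\prod_{v\in S}C_v\to\cG$ has finite kernel and cokernel. So
$\cG=\Delta\times\Gamma_S$, where $\Delta$ is finite and
$\Gamma_S\simeq\prod_{v\in S}\bZ_{\ell_v}$ is procyclic. The group $T$ maps
onto $\cG$, and the image of $T^1$ has finite index. We give $\cG$ the Haar
measure for which $\Gamma_S$ has volume one; it takes $p$-integral values on
compact open sets.

The point $(\sigma(\vt))_{\sigma\in\Sigma}$ of the product of upper
half-planes defines a polarised abelian variety $A_0$ of CM type $(K,\Sigma)$,
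with a level structure. Together with a trivialisation of the multiplicative
part of $A_0[p^\infty]$, it gives a $W(\bF)$-point $x_0$ of the Igusa tower
\cite[\S3]{Hs}. We use the same symbols for the reductions. The $F$-linear
endomorphism algebra of $A_0$ over $\bF$ is $K$, because $A_0$ is ordinary. Up
to complex conjugation, it acts on the level structure through
\eqref{E:embed}.

\begin{lemma} \label{L:frob}
Suppose given finitely many regular functions on $I_U$. If $Q=p^{2j}$ with $j$
sufficiently divisible, then there is a $\pi\in T^1$ such that each of these
functions $f$ satisfies
$$
f(x_0h)^Q=f(x_0\pi h)\qquad\text{for all $h\in G^1$.}
$$
\end{lemma}

\begin{proof}
For $x\in I(\bF)$, let $\Fr(x)$ be obtained by conjugating $x$ by the $Q$-th
power automorphism of $\bF$, and then multiplying the level structure by
$Q^{-1/2}$ so that it is again symplectic. The map $\Fr$ commutes with $G^1$.
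If $Q^{1/2}\equiv1\pmod N$, it induces the usual Frobenius on $I_U(\bF)$. Thus
$f(\Fr(x))=f(x)^Q$ once $f$ is defined over $\bF_Q$. We may also assume that
$A_0$, with all structures except the prime-to-$p$ level structure, is defined
over $\bF_Q$. Its Frobenius endomorphism is an element of $K$ of relative norm
$Q$. Dividing by $Q^{1/2}$, we obtain $\pi\in T^1$ with $\Fr(x_0)=x_0\pi$.
\end{proof}

\begin{proposition} \label{P:cmdense}
Let $(a_\delta)_{\delta\in\Delta}$ be elements of $T$ representing the members
of a coset of $\Delta$ in $\cG$. Let
$h_n=\diag(c_n,c_n^{-1})\in\SL_2(F_S)$, with $c_n\to0$ at every $v\in S$. Then
the points
$$
(x_0\,b\,a_\delta h_na_\delta^{-1})_{\delta\in\Delta},\qquad
b\in T^1,\ n\geq1,
$$
are Zariski dense in $I_U^\Delta$.
\end{proposition}

\begin{proof}
Let $\Xi_n$ be the set of these points for a given $n$. Choose $q$ as in
Theorem \ref{T:dense} and prime to $S$. Since $a_\delta h_na_\delta^{-1}$ is
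trivial outside $S$, the set $\Xi_n$ has the required stability. At $v\in S$
we have
\begin{equation} \label{E:conj}
h_n^{-1}(a\vt+a')h_n=
\begin{pmatrix}a'&a\vt^2c_n^{-2}\\ac_n^2&a'\end{pmatrix}.
\end{equation}
Hence the $O_F$-linear endomorphism rings of the coordinates of the points of
$\Xi_n$ are orders of $K$ whose conductors at $v$ tend to infinity with $n$.
This gives condition (a).

Suppose that (b) fails for a pair $\delta,\delta'$. For infinitely many $n$,
the isogeny gives an $\alpha_n\in K^\times$ that lies in a fixed compact subset
of $(K\otimes\bQ_p)^\times$, and for which
$$
h_n^{-1}\cdot\alpha_na_\delta a_{\delta'}^{-1}\cdot h_n
$$
lies in a fixed compact subset of $G$. By \eqref{E:conj}, the $\alpha_n$ lie
in a compact set of finite ideles of $K$, and
$\alpha_na_\delta a_{\delta'}^{-1}$ tends to $1$ in $K_v^\times/F_v^\times$ for
each $v\in S$. Since $K_\infty^\times/F_\infty^\times$ is compact,
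$K^\times/F^\times$ is discrete in the quotient of the finite ideles of $K$ by
those of $F$. So we may assume that $\alpha_n$ is constant modulo $F^\times$.

The class of $a_\delta a_{\delta'}^{-1}$ in $\cG$ is thus represented by a
finite idele $z$ that is trivial at $S$. This class has finite order $j$, so
$z^j=\alpha c$ modulo ideles of $F$, with $\alpha\in K^\times$ and
$c\in\prod_{v\notin S}C_v$. Looking at a place of $S$, we find that
$\alpha\in F^\times$. Then $z_v^j\in C_v$, and so $z_v\in C_v$, for all
$v\notin S$. Hence $z$ is trivial in $\cG$, and $\delta=\delta'$. This proves
(b), and Theorem \ref{T:dense} applies.
\end{proof}

\section{The Eisenstein measure} \label{S:eis}

In this section we express $\cL_\Sigma$, on infinitely many branches at once,
in terms of a single Eisenstein measure. The construction is that of Katz
\cite{K}, in the adelic form of \cite[\S4]{Hs}, with different local data at
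finitely many places away from $p$.

We keep the notation of Section \ref{S:cm}, and we fix a self-dual $\lambda$
of type $(1,0)$. Let $\xi=\lambda\kappa$, where $\kappa$ is a character of
$\Gamma$, and put $\omega:=\xi|_{\bA_F^\times}$. Assume for the moment that
$\xi$ has type $(k,0)$ with $k\geq1$. For each finite $v\nmid p$ we define a
locally constant function $\varphi_v$ on $K_v-\{0\}=F_v^2-\{0\}$, satisfying
$\varphi_v(zx)=\omega(z)^{-1}\varphi_v(x)$ for $z\in F_v^\times$.

(1) If $v\notin S$ and $\lambda_v$ is unramified, then
$$
\varphi_v(x):=\int_{F_v^\times}\one_{O_{K,v}}(zx)\,\omega(z)\,d^\times z.
$$

(2) If $v\notin S$ and $\lambda_v$ is ramified, then $\varphi_v$ is
$\xi_v^{-1}$ on the inverse image of $C_v$, and is zero elsewhere.

(3) If $v\in S$ and $\ell=\ell_v$, we choose an integer $R_v\geq3$. We set
$\varphi_v(0,b):=0$ and
$$
\varphi_v(1,b)=\varphi_{v,R_v}(1,b):=
\ell^{-R_v}\,\be_v(b)\,\one_{\ell^{-R_v}\bZ_\ell}(b).
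$$

Self-duality implies that $v$ is unramified in $K$ in case (1), and that
$\lambda$ is ramified at every place above $v$ in case (2). In case (3), a
direct calculation gives
\begin{align}
\varphi_{v,R_v}(x)&=\ell^{3-R_v}
\sum_{y\in\ell^{-R_v}\bZ_\ell/\ell^{-3}\bZ_\ell}
\be_v(-y)\,\varphi_{v,3}(x\,u(y)), \label{E:down}\\
\varphi_{v,3}(x)&=\sum_c\eta_v(c)\,\varphi_{v,R_v}(x\diag(c^{-1},c)).
\label{E:up}
\end{align}
In \eqref{E:up}, $c$ runs over a set of units whose squares represent
$(1+\ell^3\bZ_\ell)/(1+\ell^{R_v}\bZ_\ell)$.

For $\beta\in F_v^\times$ and $g\in\GL_2(F_v)$, put
$$
W_v(\beta,g):=\int_{F_v}\varphi_v((1,y)g)\,\be_v(-\beta y)\,dy,
$$
the integral being taken over any sufficiently large ball. (The measures give
volume one to $O_{F,v}$ and $O_{F,v}^\times$.) This is a finite sum; in case
(1), one integrates first over $y$. It depends on $\kappa$ only through
$\kappa|_{\Gamma^+}$, and is given by an element of the group ring
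$\cO[\Gamma^+]$. We use this element to define $W_v$ for all $\kappa$.

\begin{proposition} \label{P:eis}
For each $g\in G$ and $R=(R_v)_{v\in S}$ there is a measure on $\Gamma$, with
values in $p$-adic modular forms over $\cO$, whose integral against $\kappa$
has $q$-expansion
\begin{equation} \label{E:qexp}
\cE_R^g(\xi)=\sum_\beta N_{F/\bQ}(\beta)^{-1}
\prod_{w\in\Sigma_p}\xi_w(\beta)\prod_{v\nmid p\infty}W_v(\beta,g_v)\;q^\beta.
\end{equation}
Here $\beta$ runs over the totally positive elements of $F$ that are units
above $p$. For $h\in G^1$ we have $\cE_R^{hg}(\xi)(x)=\cE_R^g(\xi)(xh)$. For
$g\in\GL_2(F_S)$, the function $a\mapsto\xi(a)\cE_R^{ag}(\xi)(x_0)$ on $T$
factors through a finite quotient of $\cG$ independent of $\kappa$.
\end{proposition}

\begin{proof}
Fix $k>2$ such that $\lambda^{k-1}$ factors through $\Gamma$, and suppose first
that $\xi$ is the product of $\lambda^k$ and a character of $\Gamma$ of finite
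order. In this paragraph $\xi$ denotes the complex character. At
$\sigma\in\Sigma$, put $\varphi_\sigma(a,b):=(a\sigma(\vt)+b)^{-k}$. At
$v=w\ov w$ with $w\in\Sigma_p$, define $\varphi_v$ as in (1), but with
$\one_{O_{K,v}}$ replaced by
$$
\Phi_v(a,b):=(\xi_{\ov w}^{-1}\one_{O_{F,v}^\times})(a)\cdot
(\xi_w\one_{O_{F,v}^\times})^\wedge(b),
$$
where ${}^\wedge$ is the Fourier transform. Put $\varphi=\prod_v\varphi_v$. The
series
$$
E(g):=\sum_{x\in K^\times/F^\times}\varphi(xg)
$$
converges absolutely, and defines a holomorphic Hilbert modular form of weight
$k$. Its level away from $p$ is independent of $\xi$, and its level at $p$ is
of type $\Gamma_1$. For $g\in G$, the translate $E(\,\cdot\,g)$ has no constant
term, since $\Phi_v(0,b)=0$. Its Whittaker integrals at infinity contribute a
constant times $N_{F/\bQ}(\beta)^{k-1}$, and the one at $v\mid p$ is
$\xi_w(\beta)\one_{O_{F,v}^\times}(\beta)$.

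Passing to the $p$-adic avatar of $\xi$, we see that a constant multiple of
the restriction of $E(\,\cdot\,g)$ to $\SL_2$ has the expansion
\eqref{E:qexp}. The coefficients in \eqref{E:qexp} are given by elements of
$\cO[[\Gamma]]$, so the $q$-expansion principle yields the measure.

It is enough to check the remaining assertions for the same $\xi$. The first
is clear. For the second, the comparison of complex and $p$-adic CM values
\cite[\S\S2.4--2.6]{K} gives $\cE_R^g(\xi)(x_0)=C_kE(g\varsigma)$. Here
$C_k\neq0$ depends only on $k$, and $\varsigma\in\SL_2(O_F\otimes\bZ_p)$ carries
the coordinates $(a,b)$ on $K_v$ to unit multiples of the coordinates of
$K_{\ov w}\times K_w$. By our choice of the $\varphi_v$, the function
$a\mapsto\xi(a)E(ag\varsigma)$ on $\bA_K^\times$ is invariant under
$K^\times\bA_F^\times K_\infty^\times$, under $C_v$ for $v\notin S$, and under
a fixed open subgroup at $S$.
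\end{proof}

When every $R_v$ is $3$, we omit $R$ from the notation. The use of an index
$\beta$ with just one new prime factor in the next lemma is taken from
\cite{Bu}.

\begin{lemma} \label{L:coeff}
Let $g\in G$ and $\kappa=\langle\bN\rangle^s$. Every non-empty open subset of
$(O_F\otimes\bZ_p)^\times$ contains a totally positive $\beta\in F$ for which
$\prod_{v\nmid p\infty}W_v(\beta,g_v)$ vanishes to order at most one at $s=0$.
\end{lemma}

\begin{proof}
For $v\nmid p$ outside a finite set $B$, all data are unramified, and
$$
W_v(\beta,g_v)=\sum_{i=0}^{v(\beta)}
\bigl(\eta(v)\langle N_{F/\bQ}v\rangle^{-2s}\bigr)^i.
$$
Suppose that $v\in B$ and $s=0$. The function $y\mapsto\varphi_v((1,y)g_v)$ is
non-zero, and it is $O(|y|^{-1})$, hence square-integrable. Its Fourier
transform $W_v(\,\cdot\,,g_v)$ is locally constant on $F_v^\times$, and so is
non-zero on some non-empty open set.

By weak approximation and Dirichlet's theorem for ray classes, there is a
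totally positive $\beta$ lying in these open sets, and in the given one above
$p$, whose divisor outside $B$ is a single prime $\fr$. The product is then a
function that is non-zero at $s=0$, multiplied by
$1+\eta(\fr)\langle N_{F/\bQ}\fr\rangle^{-2s}$. The result follows, since
$\log_pN_{F/\bQ}\fr\neq0$.
\end{proof}

Now let $\chi_1,\chi_2,\dots$ be characters of $\cG/\Delta$ such that, for each
$v\in S$, the $\ell_v$-part of the order of $\chi_n$ tends to infinity. There
are $t_n\in F_S^\times$, tending to $0$ at every $v\in S$, such that
\begin{equation} \label{E:tn}
\chi_n(\exp(y/\vt))=\be(-y/t_n)
\end{equation}
for all $y$ in a fixed neighbourhood of $0$ in $F_S$. After passing to a
subsequence, we may assume that the $t_n$ lie in one class modulo squares. We
can then choose $z_n\in F_S^\times$ so that
$$
g_n:=z_n\diag(t_n,1)\in\GL_2(F_S)
$$
has determinant independent of $n$. The elements $h_n:=g_ng_1^{-1}$ are as in
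Proposition \ref{P:cmdense}. It follows from \eqref{E:embed} that
\begin{equation} \label{E:limit}
g_n^{-1}\exp(t_ny/\vt)\,g_n\longrightarrow u(y),
\end{equation}
uniformly for $y$ in any compact subset of $F_S$.

\begin{proposition} \label{P:period}
For each sufficiently large $n$ we have, as functions of $\kappa$,
$$
\int_\cG\chi_n(a)\,\xi(a)\,\cE^{ag_n}(\xi)(x_0)\,da\doteq\cL_\Sigma(\xi\chi_n).
$$
\end{proposition}

\begin{proof}
It suffices to treat the characters $\xi$ of type $(k,0)$ used in the proof of
Proposition \ref{P:eis}. Unfolding the series $E$, we find that the integral
is a non-zero constant times
$$
\prod_{v\nmid\infty}\int_{K_v^\times/F_v^\times}
\varphi_v(x(g_n\varsigma)_v)\,(\xi\chi_n)_v(x)\,dx.
$$
The factor at a place of type (1) is the Euler factor of $L(\xi\chi_n,0)$. The
factor at a place of type (2) is the volume of $C_v$. At $v\mid p$, where
$\chi_n$ is unramified, Tate's local functional equation shows that the factor
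is the one in \eqref{E:interp}, up to $\doteq$.

Let $v\in S$. The integrand is supported on the classes of $x=\vt+t_ny$ with
$y\in\ell_v^{-3}\bZ_{\ell_v}$. Modulo $F_v^\times$ we have
$1+t_ny/\vt=\exp(t_ny'/\vt)$, where $y'=y+O(t_n^2)$. So for large $n$,
\eqref{E:tn} gives $(\xi\chi_n)_v(x)=(\xi\chi_n)_v(\vt)\,\be_v(-y)$. On its
support, the integrand is therefore equal to the constant
$$
\ell_v^{-3}\,\omega_v(z_nt_n)^{-1}(\xi\chi_n)_v(\vt),
$$
and the factor at $v$ is $\doteq1$.

The character $\xi\chi_n$ is ramified above all places of types (2) and (3).
The result now follows from \eqref{E:interp}.
\end{proof}

\section{Proofs of Theorems \ref{T:A} and \ref{T:B}} \label{S:proof}

We can now combine the results of the last two sections. Call a branch
\emph{good} if $\cL^{(e)}$ has no zero on it. By Lemma \ref{L:sign}(d),
Theorem \ref{T:B} is a consequence of the following statement.

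\begin{theorem} \label{T:good}
Let $S$ and $\fn$ be as in Theorem \ref{T:B}. Among the branches whose
conductor away from $S$ and $p$ divides $\fn$, all but finitely many are good.
\end{theorem}

\begin{proof}
Suppose that infinitely many are not good, and choose $\lambda$ of type $(1,0)$
on one of them. The characters on the other branches differ from $\lambda$ by
characters of a group which is the product of $\Gamma^-$, a finite group, and
$\prod_{v\in S}\bZ_{\ell_v}$. We pass to a sequence of these branches for which
the component on the finite group is constant, and each $\ell_v$-component
either is constant or has order tending to infinity. We absorb the constant
components into $\lambda$, and remove the corresponding primes from $S$.

We are then in the situation of Proposition \ref{P:period}, with $S$ non-empty,
and no branch through a character $\lambda\chi_n$ is good.
\smallskip

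\emph{Step 1: the leading form.} Expand
$$
\cE_R^g(\lambda\nu\langle\bN\rangle^s)=\sum_{i\geq0}\cE^g_{R,i}(\nu)\,s^i.
$$
The $\cE^g_{R,i}(\nu)$ are $p$-adic modular forms of norm at most one. As the
$W_v$ do not depend on $\nu$, formula \eqref{E:qexp} shows that the $\beta$-th
coefficient of $\cE^g_{R,i}(\nu)$ is that of $\cE^g_{R,i}(1)$ multiplied by
$\prod_{w\in\Sigma_p}\nu_w(\beta)$. This multiplier is a principal unit,
because $\Gamma^-$ is a pro-$p$ group.

Put $\Omega:=G^1Tg_1$. This set is stable under multiplication by $G^1$ on
either side, and it contains every $ag_n$ with $a\in T$. Let $i$ be minimal
such that $\cE_i^g(1)\neq0$ for some $g\in\Omega$. By Lemma \ref{L:coeff}, we
have $i\leq1$. Since $\cO$ is a discrete valuation ring, we may choose
$C\in\cO$ with $|C|=\max_{g\in\Omega}\|\cE^g_i(1)\|$. For $g\in\Omega$, set
$$
f^g:=C^{-1}\cE_i^g(1),\qquad f_R^g:=C^{-1}\cE^g_{R,i}(1).
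$$
All of these forms are integral, by \eqref{E:down}. There is an $a_0\in T$ with
$\ov f^{\,a_0g_1}\neq0$. By \eqref{E:up}, $f^g$ is a signed sum of
$G^1$-translates of $f^g_R$, and so
\begin{equation} \label{E:nonzero}
\ov f_R^{\,a_0g_1}\neq0\qquad\text{for every $R$.}
\end{equation}

Taking coefficients of $s^i$ in the last assertion of Proposition \ref{P:eis},
we see that
$$
\Psi_n(a):=\ov\lambda(a)\,\ov f^{\,ag_n}(x_0)\qquad(a\in T)
$$
defines a locally constant function $\cG\to\bF$. Consider the integral in
Proposition \ref{P:period}, with $\kappa=\nu\langle\bN\rangle^s$. It is
divisible by $s^i$. For \emph{every} $\nu$, its coefficient of $s^i$ is $C$
times an integral element whose reduction is $\int_\cG\ov\chi_n\Psi_n$.

Suppose that this reduction is non-zero. On the branch through
$\lambda\chi_n$, the function $\cL^{(i)}$ then has no zero, and $\cL^{(0)}$
vanishes identically if $i=1$. Lemma \ref{L:sign}(c) gives $i=e$, so the branch
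is good. Our assumption therefore implies that
\begin{equation} \label{E:vanish}
\int_\cG\ov\chi_n\Psi_n=0\qquad\text{for all large $n$.}
\end{equation}

\emph{Step 2: conjugation by Frobenius.} Choose a finite set $D\subset T$ such
that $T^1D$ maps onto $\cG$. For $b\in T^1$ and $a\in T$ we have
\begin{equation} \label{E:move}
f_R^{bag_n}(x_0)=f_R^{ag_1}(x_0\,b\,ah_na^{-1}).
\end{equation}
Apply Lemma \ref{L:frob} to the functions $\ov f^{\,ag_1}$ with $a\in D$, taking
a common level for them. We may assume that $\ov\lambda$ has values in $\bF_Q$
and that $\ell_v^3\mid Q-1$ for all $v\in S$. Then \eqref{E:move} gives
$$
\Psi_n(a)^Q=\ov\lambda(\pi)^{-1}\Psi_n(\pi a)\qquad(a\in\cG),
$$
with $Q$ and $\pi$ independent of $n$. Raising \eqref{E:vanish} repeatedly to
the $Q$-th power, we obtain $\int_\cG\ov\chi_n^{\,Q^j}\Psi_n=0$ for all
$j\geq0$.

Let $R_v$ be the exponent of $\ell_v$ in $Q-1$, and put
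$M:=\prod_v\ell_v^{R_v}$. Since the $\ell_v$ are distinct, the powers of $Q$
are dense in $\prod_v(1+\ell_v^{R_v}\bZ_{\ell_v})$. Hence
$\int_\cG\ov\chi_n^{\,1+Mj}\Psi_n=0$ for all $j\in\bZ$. The order of $\chi_n$ is
prime to $p$, so orthogonality of characters gives
\begin{equation} \label{E:coset}
\int_{\Ker(\chi_n^M)}\ov\chi_n(a')\,\Psi_n(aa')\,da'=0
\qquad\text{for all $a\in\cG$.}
\end{equation}

\emph{Step 3: a relation of bounded length.} The groups
$\Gamma_S\cap\Ker(\chi_n^M)$ shrink to the identity as $n\to\infty$. So for
large $n$, \eqref{E:tn} shows that
$$
\Ker(\chi_n^M)=\Delta\times\{\exp(t_ny/\vt):y\in\Lambda\},\qquad
\Lambda:=\prod_{v\in S}\ell_v^{-R_v}\bZ_{\ell_v}.
$$
For large $n$ and all $y\in\Lambda$, the characters $\lambda$ and $\chi_n$ take
the values $1$ and $\be(-y)$ at $\exp(t_ny/\vt)$. Moreover, \eqref{E:limit}
gives
$$
f^{a\exp(t_ny/\vt)g_n}=f^{ag_nu(y)}\qquad(a\in T).
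$$
By \eqref{E:down}, the average of $\be(-y)f^{ag_nu(y)}$ over $y\in\Lambda$ is
$f_R^{ag_n}$.

Lift the elements $\delta$ of $\Delta$ to $T$, lifting $1$ to $1$, and put
$a_\delta:=a_0\delta$. Take $a=ba_0$ in \eqref{E:coset}, with $b\in T^1$, and
use \eqref{E:move}. We obtain
$$
\sum_{\delta\in\Delta}\ov\lambda(\delta)\,
\ov f_R^{\,a_\delta g_1}(x_0\,b\,a_\delta h_na_\delta^{-1})=0
$$
for all $b\in T^1$ and all large $n$. The finitely many functions
$\ov f_R^{\,a_\delta g_1}$ do not depend on $n$, so they are all defined on one
variety $I_U$. By Proposition \ref{P:cmdense}, the function
$$
(x_\delta)_\delta\longmapsto
\sum_\delta\ov\lambda(\delta)\,\ov f_R^{\,a_\delta g_1}(x_\delta)
$$
vanishes on $I_U^\Delta$. Hence $\ov f_R^{\,a_0g_1}$ is constant. Its
$q$-expansion has no constant term, so it is zero. This contradicts
\eqref{E:nonzero}.
\end{proof}

To deal with the finitely many remaining branches, we use the following
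result. It is essentially due to Burungale \cite{Bu}. We indicate the
deduction from \cite{Hs}, to make clear that no hypothesis on class numbers is
needed.

\begin{proposition} \label{P:generic}
The function $\cL^{(e)}$ does not vanish identically on any branch.
\end{proposition}

\begin{proof}
By Lemma \ref{L:sign}(c), we may assume that $e=1$. Choose $\lambda$ of type
$(1,0)$ on the branch. For sufficiently divisible $j>0$, the character
$\xi_j:=\lambda^{1+j}$ has the form $\lambda\nu_j\langle\bN\rangle^{j/2}$. If
$\cL^{(1)}=0$, then the element $\nu\mapsto\cL_\Sigma(\xi_j\nu)$ of
$\cO[[\Gamma^-]]$ is divisible by $j^2$.

According to \cite[Theorem 5.5]{Hs}, the $\mu$-invariant of this element is the
infimum of the valuations of the Fourier coefficients of finitely many toric
Eisenstein series attached to $\xi_j$. These coefficients have the form
\eqref{E:qexp}, with $\beta$ confined to a residue class modulo $p$, and with
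other choices of $\varphi_v$ at finitely many places. The proof of Lemma
\ref{L:coeff} applies to them, since it uses only that each $\varphi_v$ is
non-zero at $s=0$ and that the $W_v$ are analytic in $s$. So the
$\mu$-invariant is at most $\ord_p(j)+O(1)$. Letting $\ord_p(j)\to\infty$, we
obtain a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A}(a) and (c)]
Here $F=\bQ$, and we may assume that $S$ is stable under conjugation. The set
of rational primes below $S$, other than $p$, satisfies the conditions of
Theorem \ref{T:B}. By Theorem \ref{T:good}, all but finitely many of the
branches unramified outside $S$ and $p$ are good. On each of the others,
$\cL^{(e)}$ is a non-zero power series in one variable over $\cO$, by
Proposition \ref{P:generic}. It has finitely many zeros, by the Weierstrass
preparation theorem. Hence
$$
\ord_{s=1}L_\fp(\lambda,s)=e(\lambda)
$$
for all but finitely many self-dual $\lambda$ unramified outside $S$.

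If neither $\phi$ nor $\phi^*$ is an exception, then by \eqref{E:flip} the
orders of vanishing at $\phi$ and $\phi^*$ are $(0,1)$ or $(1,0)$. By Corollary
\ref{C:rank}, $r(\phi)$ is $0$ in the first case and $1$ in the second. This
proves (a).

If $\cL_\fp(\lambda)\neq0$, then $e(\lambda^*)=1$. So
$L'_\fp(\lambda^*,1)\neq0$ unless $\lambda^*$ is an exception, and (c) follows
from (b).
\end{proof}

\begin{remark} \label{R:sharp}
Theorem \ref{T:B} is false in general if $S$ contains a prime of local degree
two, or two primes of the same residue characteristic. Let $\psi$ be the
character of an elliptic curve over $\bQ$ with root number $-1$ and complex
multiplication by $K_0$, and let $p$ and $\ell$ split in $K_0$. Choose a real
quadratic field $F$, unramified at $p$, such that the primes ramified in either
of $K_0$ and $F$ split in the other. The prime $\ell$ may be taken to be split,
inert or ramified in $F$. Put $K=K_0F$, with the induced CM type, and let
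$\theta$ be the quadratic character of $K/K_0$.

Let $\chi$ be a finite order character of the anticyclotomic
$\bZ_\ell$-extension of $K_0$. Both $\chi$ and $\theta$ are trivial at the
non-split primes of $K_0$. As in the proof of Lemma \ref{L:sign}(b), we have
$w(\psi\chi)=w(\psi\chi\theta)=-1$. So $\lambda=(\psi\chi)\circ N_{K/K_0}$
satisfies $e(\lambda)=0$ and $\cL_\Sigma(\lambda)=0$, however ramified $\chi$
may be. \qed
\end{remark}

\begin{thebibliography}{99}

\bibitem{A1}
A. Agboola, \emph{On Rubin's variant of the $p$-adic Birch and Swinnerton-Dyer
conjecture}, Compos. Math. {\bf 143} (2007), 1374--1398.

\bibitem{A2}
A. Agboola, \emph{On Rubin's variant of the $p$-adic Birch and Swinnerton-Dyer
conjecture II}, Math. Ann. {\bf 349} (2011), 807--837; arXiv:0907.4391.

\bibitem{AH}
A. Agboola, B. Howard, \emph{Anticyclotomic Iwasawa theory of CM elliptic
curves} (with an appendix by K. Rubin), Ann. Inst. Fourier {\bf 56} (2006),
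1001--1048.

\bibitem{BDP}
M. Bertolini, H. Darmon, K. Prasanna, \emph{$p$-adic Rankin $L$-series and
rational points on CM elliptic curves}, Pacific J. Math. {\bf 260} (2012),
261--303.

\bibitem{Bu}
A. Burungale, \emph{On the $\mu$-invariant of the cyclotomic derivative of a
Katz $p$-adic $L$-function}, J. Inst. Math. Jussieu {\bf 14} (2015), 131--148.

\bibitem{BD}
A. Burungale, D. Disegni, \emph{On the non-vanishing of $p$-adic heights on CM
abelian varieties, and the arithmetic of Katz $p$-adic $L$-functions}, Ann.
Inst. Fourier {\bf 70} (2020), 2077--2101.

\bibitem{BHTY}
A. Burungale, W. He, Y. Tian, X. Ye, \emph{Mod $\ell$ non-vanishing of
self-dual Hecke $L$-values over CM fields and applications}, arXiv:2508.19706.

\bibitem{C}
C.-L. Chai, \emph{Every ordinary symplectic isogeny class in positive
characteristic is dense in the moduli}, Invent. Math. {\bf 121} (1995),
439--479.

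\bibitem{dS}
E. de Shalit, \emph{Iwasawa theory of elliptic curves with complex
multiplication}, Academic Press (1987).

\bibitem{E}
B. Edixhoven, \emph{Special points on products of modular curves}, Duke Math.
J. {\bf 126} (2005), 325--348.

\bibitem{Fi}
T. Finis, \emph{Divisibility of anticyclotomic $L$-functions and theta
functions with complex multiplication}, Ann. of Math. {\bf 163} (2006),
767--807.

\bibitem{H1}
H. Hida, \emph{Non-vanishing modulo $p$ of Hecke $L$-values}. In: Geometric
aspects of Dwork theory, 735--784, de Gruyter (2004).

\bibitem{H2}
H. Hida, \emph{$p$-adic automorphic forms on Shimura varieties}, Springer
(2004).

\bibitem{HT}
H. Hida, J. Tilouine, \emph{Anti-cyclotomic Katz $p$-adic $L$-functions and
congruence modules}, Ann. Sci. \'Ecole Norm. Sup. {\bf 26} (1993), 189--259.

\bibitem{Hs}
M.-L. Hsieh, \emph{On the $\mu$-invariant of anticyclotomic $p$-adic
$L$-functions for CM fields}, J. reine angew. Math. {\bf 688} (2014), 67--100.

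\bibitem{K}
N. Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. {\bf 49}
(1978), 199--297.

\bibitem{LZ}
D. Loeffler, S. Zerbes, \emph{Iwasawa theory and $p$-adic $L$-functions over
$\bZ_p^2$-extensions}, Int. J. Number Theory {\bf 10} (2014), 2045--2095.

\bibitem{LVW}
M. Longo, S. Vigni, S. Wang, \emph{A generalized Rubin formula for Hecke
characters}, arXiv:2501.03673.

\bibitem{N}
J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque {\bf 310} (2006).

\bibitem{O}
F. Oort, \emph{The isogeny class of a CM-type abelian variety is defined over
a finite extension of the prime field}, J. Pure Appl. Algebra {\bf 3} (1973),
399--408.

\bibitem{P}
G. Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and
of a theorem of Tits}, Bull. Soc. Math. France {\bf 110} (1982), 197--202.

\bibitem{R}
K. Rubin, \emph{$p$-adic $L$-functions and rational points on elliptic curves
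with complex multiplication}, Invent. Math. {\bf 107} (1992), 323--350.

\bibitem{R1}
K. Rubin, \emph{$p$-adic variants of the Birch and Swinnerton-Dyer conjecture
for elliptic curves with complex multiplication}, Contemp. Math. {\bf 165}
(1994), 71--80.

\bibitem{R2}
K. Rubin, \emph{Euler systems}, Princeton University Press (2000).

\bibitem{Si}
W. Sinnott, \emph{On a theorem of L. Washington}, Ast\'erisque {\bf 147--148}
(1987), 209--224.

\bibitem{Z}
Yu. G. Zarhin, \emph{Abelian varieties over fields of finite characteristic},
Cent. Eur. J. Math. {\bf 12} (2014), 659--674.

\end{thebibliography}
\end{document}
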